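# Counting polygonalizations is #P-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that counting the simple polygons with a given vertex set is #P-complete, even for points in general position. This settles Problem 16 of The Open Problems Project. The same holds for crossing-free Hamiltonian paths. Under the randomized Exponential Time Hypothesis, neither problem can be solved in time $2^{o(\sqrt n)}$. The known $n^{O(\sqrt n)}$ algorithms are therefore optimal up to a logarithmic factor in the exponent.

## 1. Introduction

A *polygonalization* of a finite planar set $P$ is a crossing-free straight-line Hamiltonian cycle on $P$. Let $Z(P)$ be the number of polygonalizations. Whether $Z(P)$ can be computed in polynomial time is Problem 16 in the 2001 list of Mitchell and O'Rourke [11], which became The Open Problems Project. Alegría et al. [2] enumerate the *monotone* polygonalizations with linear delay, and record the general counting problem as open.

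**Previous results.** The fastest counting algorithm, due to Marx and Miltzow [10], takes time $n^{O(\sqrt n)}$ on $n$ points and also counts crossing-free Hamiltonian paths. Sets with $k$ convex layers can be handled in time $n^{O(k)}$ [3]. Eppstein [8] lists all polygonalizations in output-polynomial time.

The known hardness results for crossing-free structures use additional constraints in the input. It is NP-complete to decide whether a given set of segments extends to a polygonalization [12, 1], and #P-complete to count the triangulations of a polygon with holes [7]. For bare point sets, a different counting problem, that of peeling sequences, was recently proved #P-complete [4]. To my knowledge, no hardness result was known for $Z(P)$.

**New results.**

**Theorem 1.** For sets $P\subset\mathbb Z^2$ with no three points collinear, counting polygonalizations and counting crossing-free Hamiltonian paths are both #P-complete under polynomial-time Turing reductions.

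The *randomized Exponential Time Hypothesis* states that, for some $\gamma>0$, 3-SAT on $N$ variables has no bounded-error algorithm with running time $O(2^{\gamma N})$.

**Theorem 2.** Under this hypothesis, neither problem can be solved in time $2^{o(\sqrt n)}L^{O(1)}$, where $n=|P|$ and $L$ is the bit length of the input.

**Method.** A bare point set has no obstacles, so every gadget can interact with every other. We overcome this in three steps.

1. One edge can be prescribed by taking a signed sum over constantly many point sets. This lets us prescribe any constant number of edges.
2. Twelve prescribed edges suffice to build a *cell*. Modulo a prime, a cell can simulate any signed combination of noncrossing connection patterns on 80 exposed points.
3. We choose the combination so that cancellation enforces one local constraint *and prescribes the twelve edges of the next cell*. A constant number of prescribed edges thus controls arbitrarily many cells.

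Modular cancellation followed by Chinese remaindering goes back to Valiant [13] and Brightwell and Winkler [5]. Describing a gadget by its vector of boundary counts is standard in holographic algorithms [14].

## 2. Preliminaries

Graphs are drawn with straight edges. A graph is *plane* if no two edges cross and no edge passes through a vertex. For a set $F$ of prescribed edges, $Z(P,F)$ counts the polygonalizations containing $F$. A point is *saturated* if it has two prescribed edges.

A *generic* choice avoids polynomially many lines. A *small* perturbation preserves all nonzero orientations of triples. For rational input, such choices can be made in polynomial time, and we nest them only a constant number of times.

**Lemma 3.** Consider a nonempty noncrossing perfect matching $\mu$ of points on a circle.

(a) If two new consecutive points are inserted, some chord $ab$ of $\mu$ can be replaced by two chords joining $a$ and $b$ to the new points, keeping the matching noncrossing.

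(b) There is a noncrossing perfect matching $\nu$ such that $\mu\cup\nu$ is a single cycle, possibly of length two.

*Proof.* For (a), use a chord bounding the face that contains the new points. For (b), remove two consecutive points matched by $\mu$, apply induction, and reinsert them into $\nu$ by (a). ∎

A *grid instance* consists of a $k\times k$ grid graph and, for each vertex $o$, a family $R_o$ of sets of edges incident with $o$. A *solution* picks one set from each family so that every edge is picked by exactly one of its ends.

**Lemma 4.** A 3-CNF formula with $N$ variables and $M$ clauses can be converted in polynomial time to a grid instance with $k=O(N+M)$ and the same number of solutions.

*Proof.* Each edge carries one bit, namely which end picks it. The family $R_o$ can express any constraint on the incident bits. Make all horizontal edges in row $i$ carry variable $i$. Make the vertical edges in column $j$ carry the running OR of the literals of clause $j$, and require the last value to be 1. Fix all other bits. ∎

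## 3. Prescribing one edge

Square brackets denote indicators.

**Lemma 5.** Let $P$ be a finite set of rational points. Let $v,v'\in P$ have no third point of $P$ on their line, and let $U$ be an open disc meeting the segment $vv'$. There are a set $A$ of 13 new vertices, a $v$–$v'$ path $\Pi$ with inner vertex set $A$, and 864 signed placements $A_\pi\subset U$ of $A$, with the following property. For every abstract graph $H$ on $P\cup A$ in which all vertices of $A$ have degree two,

$$
\sum_\pi \operatorname{sgn}(\pi)\,[H\text{ is plane on }P\cup A_\pi]
=8\,[\Pi\subseteq H,\ vv'\notin H,\ H-A+vv'\text{ is plane on }P]. \tag{1}
$$

The placements create no new collinear triples and can be computed in polynomial time.

*Proof.* **Construction.** Shrink $U$ to a tiny disc, centred on $vv'$, that meets no other line through two points of $P$. Use affine coordinates centred there, with $v$ far to the left and $v'$ far to the right on the horizontal axis. Inside $U$ choose

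- $h\approx(3,1)$ and $h'\approx(-3,-1)$;
- $u'\approx(-1,1)$ on the segment $vh$, and $u\approx(1,-1)$ on the segment $v'h'$.

The zigzag $v,h,u,u',h',v'$ touches itself at $u$ and $u'$. Call $hu$, $uu'$, $u'h'$ its *middle segments*. On each middle segment, call the ends $z_0,z_4$ and add points $z_1,z_2,z_3$ close to the quarter points. Make all choices generically. The only new collinear triples are then $(v,u',h)$, $(v',u,h')$, and those on a middle segment. Let $\Pi$ be the zigzag with each middle segment replaced by the path $z_0z_3z_2z_1z_4$.

To obtain a placement, choose a row of the table below for each middle segment. Move $z_j$ by $\delta\xi_j$ in a fixed transversal direction, called "up", where $\delta$ is small.

| row | sign | $(\xi_1,\xi_2,\xi_3)$ | $z_0z_3$ | $z_1z_4$ | $z_2z_4$ | $z_0z_4$ |
|---|---|---|---|---|---|---|
| 1 | + | $(-4,-1,-1)$ | ↓ | ↑ | ↓ | ↓ |
| 2 | + | $(-1,-1,-4)$ | ↑ | ↓ | ↓ | ↓ |
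| 3 | − | $(-4,-3,-4)$ | ↓ | ↓ | ↓ | ↓ |
| 4 | − | $(1,3,1)$ | ↑ | ↑ | ↓ | ↑ |
| 5 | + | $(1,7,12)$ | ↓ | ↑ | ↑ | ↑ |
| 6 | − | $(-12,-6,-1)$ | ↓ | ↑ | ↑ | ↓ |

The arrow in column $z_az_b$ gives the side of that segment on which all $z_j$ with $a<j<b$ lie. In every row, $z_1$ is below $z_0z_2$ and $z_2$ is above $z_1z_3$.

Next move $u'$ off $vh$ by much less than $\delta$, either towards $u$ (sign $+$) or away from it (sign $-$). Likewise move $u$ towards or away from $u'$. This gives $6^3\cdot4=864$ placements. The sign of a placement is the product of its five signs.

Two edges with distinct ends can change their crossing status between placements only if, before the perturbation, an end of one lies inside the other. Their status is then determined by the sides to which such ends are moved. So a column of the table matters only if $H$ contains that edge. Similarly, the moves of $u'$ and $u$ matter only if $H$ contains $vh$ and $v'h'$, respectively.

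**Cancellation.** The sum vanishes unless $H$ contains $vh$ and $v'h'$.

Consider one middle segment, and suppose that $z_0z_4\notin H$. Then rows 5 and 6 cancel. If also $z_0z_3\notin H$, then row 1 cancels row 4 and row 2 cancels row 3. If instead $z_1z_4\notin H$, then row 1 cancels row 3 and row 2 cancels row 4.

So we may assume that, on each middle segment, $H$ contains either $z_0z_4$ or both $z_0z_3$ and $z_1z_4$. Degrees are at most two, so each end of a middle segment has exactly one edge along that segment.

If $z_0z_4\in H$, it follows that only the last column matters. For each of its two values the signs sum to zero. We may therefore assume that $H$ contains $z_0z_3$ and $z_1z_4$ on every middle segment. These edges, with $vh$ and $v'h'$, saturate $h,u,u',h'$.

Now rows 5 and 6 cancel. In rows 3 and 4 the edges $z_0z_3$ and $z_1z_4$ cross. In rows 1 and 2 the point $z_2$ is squeezed between them, and any edge from $z_2$ to a point off the middle segment crosses one of them. Thus $z_2$ can be adjacent only to $z_1$ and $z_3$.

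**Surviving terms.** Since $z_2$ has degree two, $H\supseteq\Pi$. With rows 1 and 2, the path $\Pi$ is plane exactly when both $u$ and $u'$ have sign $+$. This leaves eight placements, all positive. In each, $\Pi$ crosses $vv'$. Since $U$ is tiny, any other segment between points of $P$ crosses $\Pi$ exactly when it crosses $vv'$. This proves (1). ∎

For $P$ in general position and $vv'\notin F$, summing (1) over the Hamiltonian cycles that contain $F$ gives

$$
8\,Z(P,F+vv')=\sum_\pi\operatorname{sgn}(\pi)\,Z(P\cup A_\pi,F). \tag{2}
$$

## 4. A programmable cell

### 4.1 States and routings

Fix 80 *gates* $g_1,\dots,g_{80}$, from left to right, on the *top line* $y=24/5$, all with $|x|<1$. Put $f_1=(3,1)$ and $f_2=(4,1)$. These 82 points are the *terminals*. Every point of the strip $2<y<4$ sees them in the clockwise order $g_1,\dots,g_{80},f_2,f_1$.

A *state* assigns a degree in $\{0,1,2\}$ to each gate, and specifies a perfect matching on $f_1$, $f_2$ and the gates of degree one. It is *noncrossing* if the matching is noncrossing in the above cyclic order. Let $T$ be the number of states. It is an absolute constant.

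Let $Q$ be a finite set in the strip that forms no collinear triple with itself or the terminals. A *routing* of $Q$ is a plane acyclic graph on $Q$ and the terminals such that

- the points of $Q$ have degree two, and $f_1,f_2$ have degree one;
- the gates have degree at most two, and no edge joins two gates.

A routing has a state, in which the two ends of each path are matched. Let $\sigma(Q)\in\mathbb Z^T$ count the routings in each state.

**Lemma 6.** Let $Q$ be as above, let $U$ be an open disc in the strip, and let $s$ be a noncrossing state. The unit vector $\mathbf 1_s$ is a rational linear combination of vectors $\sigma(Q\cup A)$ with $A\subset U$.

*Proof.* Take a tiny circle in $U$ with generic centre. For each terminal or point of $Q$, put as many new points on the circle as the degree required of it. Place them generically, very close to the ray from the centre to that point, and join them to it. Let $B$ be the set of new points.

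Join the new points belonging to terminals of degree one by chords, as prescribed by $s$. The remaining new points form consecutive pairs. Splice these pairs in one at a time by Lemma 3(a). The result is a routing $H_0$ of $Q\cup B$ with state $s$.

No other routing contains $H_0$, because only gates have spare degree. So the count vector of routings containing $H_0$ is $\mathbf 1_s$.

Every edge of $H_0$ meets $U$. Replacing an edge by a path preserves acyclicity and the state, so (1) gives the analogue of (2) for routings of each state. Apply it to the edges of $H_0$ in turn. This expresses $8^{|E(H_0)|}\mathbf 1_s$ as a signed sum of the required vectors. ∎

Let $O=(0,0)$, $e=(-3,\tfrac12)$ and $c_0=(-3,4)$. Choose generic points $c_1,\dots,c_T$ on the circle of radius 5 about $O$, in counterclockwise order strictly between $c_0$ and $(-4,3)$. The points $O$ and $c_0$ are only reference points.

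Let *sector $j$* be the open region between the rays $Oc_{j-1}$ and $Oc_j$ that lies inside both the circle and the strip. We choose a finite set $A_j$ in each sector and put

$$Q_j=\{c_1,\dots,c_{j-1}\}\cup A_1\cup\dots\cup A_j .$$

The choice is greedy. If the span of $\sigma(Q_1),\dots,\sigma(Q_{j-1})$ misses $\mathbf 1_s$ for some noncrossing $s$, Lemma 6 gives an $A_j$ for which $\sigma(Q_j)$ lies outside that span. Otherwise take $A_j=\varnothing$. Perturb $A_j$ slightly to keep general position with $e$ and all the $c_i$. The space has dimension $T$, so at the end

$$
\mathbf 1_s\in\operatorname{span}_{\mathbb Q}\{\sigma(Q_1),\dots,\sigma(Q_T)\}\quad\text{for every noncrossing }s. \tag{3}
$$

### 4.2 The cell

We now build a device that selects one of the sets $Q_j$, with a multiplicity that we control modulo $p$. Call $e$, the terminals, $c_1,\dots,c_T$, and the points of all $A_j$ the *upper points*. They lie in the upper half of the closed disc of radius 5.

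**The room.** Let $\Gamma$ be the upper left quarter of the unit circle centred at $(1,-1)$. It bulges towards $O$. Put $d=(\tfrac15,-\tfrac25)\in\Gamma$, and let $d_j$ be the intersection of $\Gamma$ with the line $c_jO$. Then $d,d_1,\dots,d_T$ occur from left to right, inside the triangle with corners $O$ and $(\pm2,-1)$.

Fix short closed arcs of $\Gamma$ inside this triangle, one between each two consecutive such points and one after $d_T$. Choose them so that no line through $O$ and a point of an arc contains an upper point. We will put *padding points* on these arcs. The *room* consists of $d$, the $d_j$, and the padding points.

**The walls.** There are twelve pairwise noncrossing prescribed edges, called *walls*. Each starts at its own *base point* on the *base line* $y=-1$.

- Each of $e,d,f_1,f_2$ has one wall going vertically down.
- Each of two *tips* $(\pm6,\tfrac92)$ has two *side walls*, going to points near $(\pm6,-1)$.
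- Each of two further tips $(\pm\eta,0)$ has two walls, going to points near $(\pm2,-1)$.

The last four walls form a roof over the room, with a pinhole at $O$. By compactness, for small $\eta$ the following holds.

> The only segments from the room to upper points that cross no wall are the segments $d_jc_j$. Any two of these cross each other.

The *inner points* are the room points and the upper points other than gates. A *filling* is a set of edges, each joining an inner point to an inner point or a gate. Together with the walls it must form a plane acyclic graph in which inner points have degree two and gates have degree at most two.

**Proposition 7.** There is a constant $p_0$ with the following property. Let $p>p_0$ be prime, and let $t\in\{-1,0,1\}^T$ be supported on noncrossing states. In time polynomial in $p$ one can construct a cell with $O(p^2)$ points such that:

1. every filling joins $d$ to $e$ by a path avoiding the terminals, so the rest of the filling has a state;
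2. for every state $s$, the number of fillings with state $s$ is congruent to $t_s$ modulo $p$;
3. no three points are collinear, except for three gates or three base points, and the inner points and tips have distinct heights.

*Proof.* In a filling, $d$ has degree one and all other room points have degree two. So an odd number of edges leave the room. By the displayed property, exactly one does, say $d_jc_j$.

This edge separates the other upper points into two sets with no edges between them. One set consists of $Q_j$ and the terminals. The other is

$$C_j=\{e\}\cup\{c_i:i>j\}\cup\bigcup_{i>j}A_i .$$

The degree sum on $C_j$ is odd, so the second edge at $c_j$ goes to $C_j$. Apart from $d_jc_j$, the filling therefore consists of three independent parts:

- a plane Hamiltonian path of the room from $d$ to $d_j$;
- a plane Hamiltonian path of $C_j\cup\{c_j\}$ from $c_j$ to $e$;
- a routing of $Q_j$.

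Conversely, no such part crosses a wall, another part, or $d_jc_j$. This proves item 1.

Let $\kappa_j$ count the paths of the second kind. We have $\kappa_j>0$. Indeed, start at the hull vertex $c_j$ and repeatedly move to a visible hull vertex of the unvisited set. While two or more points remain, at least two are visible, so $e$ can be saved for last.

By (3), each noncrossing unit vector is a rational combination of the fixed vectors $\kappa_j\sigma(Q_j)$. Let $p_0$ exceed $2T$ and all denominators in these combinations. Then we can compute residues $\omega_j$ with

$$t\equiv\sum_j\omega_j\kappa_j\,\sigma(Q_j)\pmod p .$$

Pad the room to $p^2$ points, with $k_j$ of them strictly between $d$ and $d_j$ along $\Gamma$. The room is in convex position, so a plane Hamiltonian path from $d$ to $d_j$ is a shuffle of the two boundary chains between them. The number of these paths is

$$\binom{p^2-2}{k_j}\equiv(-1)^{k_j}(k_j+1)\pmod p,$$

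because $(1+X)^{p^2-2}\equiv(1+X^{p^2})(1+X)^{-2}$. Choose $k_j$ to be the even integer in $[2p(j-1),\,2pj)$ with $k_j+1\equiv\omega_j$. These integers increase and are at most $p^2-2$, so padding realizes them. This proves item 2.

Everything except the padding is a fixed finite configuration, and all crossing relations used above are stable. Perturb it once to rational points satisfying item 3, keeping the gates, base points and room points on their respective lines and circle. Then choose rational padding points greedily so as to preserve item 3. ∎

## 5. Chaining the cells

**Theorem 8.** Take a grid instance with $m$ vertices and $S$ solutions, and a prime $p>p_0$. In time polynomial in $m$ and $p$, one can construct a set $P$ of $O(mp^2)$ points in general position and a set $F_0$ of 18 edges such that

$$Z(P,F_0)\equiv S\pmod p .$$

### 5.1 Layout and programs

Number the grid vertices $o_1,\dots,o_m$ along a path that snakes through the rows. Add a vertex $o_0$ outside the grid, next to $o_1$. The segments $o_{i-1}o_i$ form the *spine*.

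For each grid edge, put a point called a *token* slightly to one side of its midpoint, and join the token to both ends of the edge. The spine and the token edges form a plane straight-line graph, the *layout*. Cell $i$ will be a thin copy of the model cell along $o_{i-1}o_i$, with its gates near $o_i$.

List the layout edges at $o_i$ other than $o_io_{i-1}$ clockwise, starting after $o_io_{i-1}$. In this list, replace each token edge by two *channels*, whose *target* is that token. Replace $o_io_{i+1}$ by twelve *spine channels*. Their targets are the upper ends of the twelve walls of cell $i+1$, in the left-to-right order of the base points.

There are at most 20 channels. Channel $r$ has target $v_r$ and owns the four gates $g_{4r-3},\dots,g_{4r}$. The middle two are its *twins*, and the outer two are its *guards*.

Number the walls from left to right. The four tips, a path from $e$ to $d$, and a path from $f_1$ to $f_2$ pair them as

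$$(1,2),\ (3,6),\ (4,5),\ (7,8),\ (9,10),\ (11,12). \tag{4}$$

Fix $a\in R_{o_i}$. The *active* channels are the spine channels and the channels of the grid edges in $a$. Let $\mu_a$ pair $f_1$ with $f_2$, pair the two active channels of each token, and pair the spine channels as in (4). This matching is noncrossing. By Lemma 3(b), fix a noncrossing matching $\nu_a$ such that $\mu_a\cup\nu_a$ is one cycle.

For each choice $\tau$ of one twin in every active channel, define a state $s(a,\tau)$ as follows.

- The chosen twins have degree one. They and $f_1,f_2$ are matched according to $\nu_a$.
- All other gates owned by channels have degree two.
- The remaining gates have degree zero.

These states are distinct and noncrossing. Apply Proposition 7 with

$$t_{s(a,\tau)}=(-1)^{\text{number of left twins chosen by }\tau}, \tag{5}$$

and with $t_s=0$ for all other states. Delete the gates owned by no channel. This is the model of cell $i$.

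### 5.2 Coordinates

Let $w_i=o_i-o_{i-1}$, and let $w_i^\perp$ be its clockwise rotation by $90^\circ$. For a parameter $\varepsilon>0$, put $\varepsilon_i=\varepsilon^{m+2-i}$ and

$$\Phi_i(x,y)=o_{i-1}+\tfrac{5}{29}(y+1)\,w_i+\varepsilon_i\,x\,w_i^\perp .$$

We call the coordinates given by $\Phi_i^{-1}$ *frame $i$*. Limits and asymptotic notation in this section refer to $\varepsilon\to0$. Note that $\varepsilon_i\ll\varepsilon_{i+1}$.

The set $P$ contains the tokens and the $\Phi_i$-images of the inner points and tips of cell $i$. These images have distinct limits in the interior of $o_{i-1}o_i$. Before choosing $\varepsilon$, perturb the layout so that the following holds.

> **(G)** Three distinct points among these limits and the layout vertices are collinear only if they lie on one spine segment.

Each forbidden collinearity is the vanishing of a nonzero quadratic polynomial in the layout coordinates. There are polynomially many such polynomials. We can keep them all nonzero by fixing the coordinates one at a time, each from polynomially many nearby rationals.

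**Gates.** A channel of cell $i$ is *left-going* or *right-going* according to the side of the directed line $o_{i-1}o_i$ on which its layout edge lies. The left-going channels come first in our list.

Give channel $r$ an *anchor* $\alpha_r=o_i+\lambda_r\varepsilon_{i+1}w_i$. For $i<m$, the anchor tends in frame $i+1$ to a point $\beta_r$ of the base line, whose abscissa is a nonzero constant times $\lambda_r$. Choose distinct numbers $\lambda_r$, independent of $\varepsilon$, such that:

- they increase with $r$ on the left-going channels and decrease with $r$ on the right-going channels;
- for a spine channel, $\beta_r$ is the corresponding base point of the model;
- if $i<m$, no $\beta_r$ lies on a line through two non-base points of the model of cell $i+1$.

The second condition fixes the spine values. They satisfy the first condition, because the constant is positive for a left turn and negative for a right turn. They satisfy the third by Proposition 7. Choose the other values generically.

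Let $\ell_r$ be the line through $\alpha_r$ and $v_r$. Put the four gates of channel $r$ on $\ell_r$, at the points that have their model abscissas in frame $i$. They lie within $O(\varepsilon_i)$ of $\alpha_r$. In order towards $v_r$, call them

$$b_r^-,\quad g_r^-,\quad g_r^+,\quad b_r^+ .$$

The number of active left-going channels is even. Hence the sign (5) equals $(-1)^{\text{number of chosen twins }g_r^-}$.

The base points of cell $i+1$ are not added to $P$. Its walls will be the edges $g_r^+v_r$ of the spine channels of cell $i$.

**The seed.** For each base point $(x,-1)$ of cell 1, add the *seed point* $\Phi_1(x,-1-\varepsilon x^2)$. Let $F_0$ consist of the twelve walls of cell 1, starting at the seed points, and six noncrossing chords between seed points that complete (4) to one cycle. The chords lie below the parabola and the walls lie above it, so $F_0$ is plane.

**Final perturbations.** Fix $\varepsilon$ small enough. Then *raise* each $g_r^+$ by moving it a much smaller distance directly away from the point $f_1$ of its cell. Finally, perturb all points by a still smaller amount to obtain general position.

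Before these two perturbations, all coordinates are rational functions of $\varepsilon$ of degree $O(m)$, with coefficients of polynomial bit length. By Cauchy's root bound, every orientation determinant has its eventual sign once $\varepsilon\le2^{-\mathrm{poly}(m,p)}$. All crossing and containment relations used below are determined by these signs. So the construction takes polynomial time.

**The picture in frame $i$.** The inner points and tips of cell $i$ are at their model positions, and its gates tend to theirs. The gates of cell $i-1$, or the seed points if $i=1$, tend to the base line. The walls tend to the model walls. Thus cell $i$ has the same fillings as its model. By (G), every other point of $P$ is *far*: its height stays bounded and $|x|\to\infty$.

### 5.3 Each cell prescribes the walls of the next

For $a\in R_{o_i}$, consider the state $s(a,\tau)$ in which every chosen twin is $g_r^+$. Its number of fillings is congruent to 1, so we can fix one such filling. Let $K_i(a)$ consist of this filling and the edges $g_r^+v_r$ of all active channels. For $i<m$, it contains the walls of cell $i+1$.

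**Lemma 9.** Let $F=F_0\cup K_1(a_1)\cup\dots\cup K_{i-1}(a_{i-1})$. Then

$$Z(P,F)\equiv\sum_{a\in R_{o_i}}Z\bigl(P,F\cup K_i(a)\bigr)\pmod p .$$

*Proof.* The set $F$ saturates the seed points, all earlier cells, and the tips of cell $i$. Call the tokens and the points of cells $j>i$ *later points*. They are far in frame $i$. Call a segment *outer* if each of its ends is a later point or a gate of cell $i$.

**Step 1: the outside depends only on the state.** Work in frame $i$. A segment from an inner point to a later point is nearly horizontal and crosses a side wall. So a polygonalization containing $F$ consists of $F$, a filling of cell $i$, and some outer edges. No filling crosses $F$: the edges of $F$ other than the walls of cell $i$ stay away from it in the limit.

An outer segment that crosses no wall misses the convex hull of the inner points. Indeed, if it has a gate as an end, it stays near the top line while $|x|\le7$. If it joins two far points and meets that hull, it is nearly horizontal and crosses a side wall.

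For a gate $g$, call the segment $f_1g$ its *stem*. Let $qg$ be an edge of a filling. An outer segment that crosses no wall avoids $f_1q$, and has no end in the triangle $f_1qg$ except possibly $g$. It therefore crosses $qg$ exactly when it crosses the stem of $g$.

The degree and connectivity conditions on the outer edges also depend only on the state of the filling. So the number $E(s)$ of ways to complete a filling depends only on its state $s$. Proposition 7 gives

$$Z(P,F)\equiv\sum_{a\in R_{o_i}}\ \sum_\tau t_{s(a,\tau)}\,E\bigl(s(a,\tau)\bigr)\pmod p. \tag{6}$$

In these states every gate meets the filling, so the outer edges must avoid all stems. The only gates with an outer edge are the chosen twins.

**Step 2: three geometric facts.** Fix a channel and omit its index. Call the side of $\ell$ containing $f_1$ *below*. Before the final perturbations, the following hold for small $\varepsilon$.

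*(i) No later point other than $v$ lies on $\ell$.*

By (G), only a spine channel and a point of cell $i+1$ need checking. In frame $i+1$, the line $\ell$ tends to the line of a wall, which contains no third model point.

*(ii) For a later point $u\ne v$, the triangle $g^-g^+u$ contains no other point $z$ of $P$.*

Otherwise the limit $\bar z$ lies on the segment from $o_i$ to the limit $\bar u$. By (G), there are three cases.

- The point $z$ is a gate of cell $i$. The channel's own guards lie on $\ell$, outside the side $g^-g^+$. A gate of another channel is at distance $\Theta(\varepsilon_{i+1})\gg\varepsilon_i$ from the twins, in a direction tending to that of $\pm w_i$. But $\bar u$ is off the line $o_{i-1}o_i$.
- Both $z$ and $u$ belong to cell $i+1$. In frame $i+1$, both twins tend to $\beta$, which is not collinear with the model positions of $z$ and $u$.
- Both are gates of one cell $j>i+1$. The line $zu$ then tends to the line of a layout edge at $o_j$, and that line misses $o_i$.

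Each case is a contradiction.

*(iii) Of two channels of cell $i$, the one with smaller $\lambda$ has all its gates below the line of the other.*

The anchors differ by $\Theta(\varepsilon_{i+1})$ in the direction $w_i$, which is transversal to both lines. The gates are within $O(\varepsilon_i)$ of their anchors.

**Step 3: the twins cancel.** The triangle $f_1b^-b^+$ contains no later point and no gate of another channel, as is clear in frame $i$. A segment from a twin to such a point below $\ell$ enters this triangle, so it crosses the stem of a guard. By (iii), no outer edge joins two channels. Hence every chosen twin is joined to a later point $u$. By (i), there are three cases.

- *$u$ is below $\ell$.* Neither twin can be joined to $u$.
- *$u$ is above $\ell$.* Either twin can replace the other without creating a crossing. The twins' own stems cross neither $g^-u$ nor $g^+u$. By (ii), any other stem or edge that crosses exactly one of these segments must cross $g^-g^+$. No stem or edge of $F$ does so. An outer edge doing so would enter the triangle $f_1g^-g^+$ and cross a stem.
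- *$u=v$.* The segment $g^-v$ crosses the stem of $g^+$, because $g^+$ was raised. So only $g^+$ can be joined to $v$.

The first two cases are unaffected by the final perturbations.

Fix $a$ in (6). Suppose a completion joins some active channel to a point other than its target. Switch the chosen twin in the first such channel. This keeps the completion crossing-free. It also preserves the single-cycle condition, because $\nu_a$ does not depend on $\tau$. The switch is an involution and reverses the sign, so all these completions cancel.

The remaining completions use $g_r^+v_r$ in every active channel and have sign $+1$. Their number is $Z(P,F\cup K_i(a))$. ∎

### 5.4 Proof of Theorem 8

Applying Lemma 9 for $i=1,\dots,m$ gives

$$Z(P,F_0)\equiv\sum_{a_1,\dots,a_m}Z\bigl(P,\ F_0\cup K_1(a_1)\cup\dots\cup K_m(a_m)\bigr)\pmod p .$$

Let $F$ be the prescribed graph in one term. Every point other than a token has degree two in $F$. The degree of a token is twice the number of ends that picked its grid edge. So the term is zero unless $(a_1,\dots,a_m)$ is a solution. For a solution, $F$ is 2-regular. We show that it is connected and plane, so that the term equals one.

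*Connected.* Take $F_0\cup K_1\cup\dots\cup K_{i-1}$ and add two abstract links, $d$–$e$ and $f_1$–$f_2$, in cell $i$. We claim that these edges form one cycle. For $i=1$, this is how the seed chords were chosen.

Now add $K_i$ and, if $i<m$, the two links of cell $i+1$. The link $d$–$e$ of cell $i$ is replaced by a path. The link $f_1$–$f_2$ is replaced by a subdivision of the cycle $\mu_{a_i}\cup\nu_{a_i}$ with the pair $f_1f_2$ of $\mu_{a_i}$ removed. This is also a path. The claim follows by induction, and the last step shows that $F$ is one cycle.

*Plane.* The graph $F_0$ is plane, and so is each filling together with its walls. All edges converge to parts of the plane layout. It remains to check the edges $g_r^+v_r$ of cell $i$ against its stems and against each other.

Consider a right-going channel $r$ in frame $i$; the left-going case is symmetric. Its edge passes above its own guard $b_r^+$, because $g_r^+$ was raised. It passes above the gates of all channels $r'>r$, because $\lambda_{r'}<\lambda_r$. So it crosses no stem.

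Take two right-going edges that follow different layout edges. The one with smaller index starts further along $w_i$ and turns less sharply, so they diverge. Two edges that follow the same layout edge either share their target token or are walls of cell $i+1$, so they do not cross. A left-going edge and a right-going edge have disjoint ranges of abscissas. Thus $F$ is plane, and the sum equals $S$. ∎

## 6. Proofs of the main theorems

**Theorem 1 for polygonalizations.** Membership in #P is immediate. Counting the solutions of a 3-CNF formula is #P-hard, so by Lemma 4 it is #P-hard to compute the number $S\le2^{2m}$ of solutions of a grid instance.

Apply Theorem 8 for each of the first $2m+1$ primes above $p_0$. These primes are $O(m\log m)$. Applying (2) eighteen times computes each $Z(P,F_0)$ from a constant number of values $Z(P')$, where each $P'$ is in general position and has $|P|+O(1)$ points. Clearing denominators makes the coordinates integers. The Chinese remainder theorem recovers $S$.

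**Theorem 1 for paths.** Let $W(P)$ count the crossing-free Hamiltonian paths. This function is also in #P. In Lemma 5, choose one of the three points $z_2$. Obtain $A'_\pi$ from $A_\pi$ by splitting this point into two extremely close copies, in a fixed generic direction. We claim that

$$\sum_\pi\operatorname{sgn}(\pi)\bigl(W(P\cup A'_\pi)-2W(P\cup A_\pi)\bigr)=16\,Z(P,\{vv'\}). \tag{7}$$

The cancellation part of the proof of Lemma 5 used only that degrees are at most two, so it applies to paths. It also survives the split. Edges at the two copies can cross only if they leave on the same side of the line through the copies, and then their angular order decides. This order can depend on the placement only for the target pairs $z_0,z_1$ and $z_3,z_4$. It is constant for the first pair, and is recorded by column $z_2z_4$ for the second.

In the terms that remain, $z_2$ or its copies can be adjacent only to $z_1$, to $z_3$, and to each other. Each of $z_1,z_3$ has one free edge.

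If the copies are adjacent, contract them. This maps such paths two-to-one onto the remaining paths of the unsplit set, so they cancel in (7). If the copies are not adjacent, they are the two ends of the path. Identifying them maps these paths two-to-one onto the remaining Hamiltonian cycles, whose signed count is $8Z(P,\{vv'\})$. This proves (7).

Finally, $Z(P)=\frac12\sum_{v'\ne v}Z(P,\{vv'\})$ for any fixed $v$. So $Z$ on $n$ points reduces to $O(n)$ evaluations of $W$ on $n+O(1)$ points. ∎

**Theorem 2.** We use two published results.

- *Sparsification* [9]. For every $\gamma>0$, a 3-CNF formula on $N$ variables can be written, in time $2^{\gamma N}N^{O(1)}$, as a disjunction of at most $2^{\gamma N}$ 3-CNF formulas on the same variables, each with $O_\gamma(N)$ clauses.
- *Isolation* [6]. If 3-SAT restricted to formulas with at most one solution can be solved in time $O(2^{\gamma N})$ for every $\gamma>0$, then 3-SAT can be solved in randomized time $O(2^{\gamma N})$ for every $\gamma>0$.

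Suppose that either counting problem can be solved in time $2^{o(\sqrt n)}L^{O(1)}$. By (7), so can the problem of computing $Z$.

Fix one prime $p>p_0$, and sparsify a formula that has at most one solution. Each resulting formula has zero or one solutions, so its count modulo $p$ decides its satisfiability. By Lemma 4, Theorem 8 and (2), that residue is obtained from constantly many sets of $O_\gamma(N^2)$ points of polynomial bit length. This takes time $2^{o(N)}$ per formula.

The total time is $2^{\gamma N+o(N)}$ for every $\gamma>0$. By isolation, this contradicts the hypothesis. ∎

**Scope.** The coordinates in the reduction have polynomially many bits but are not polynomially bounded in magnitude. The proof relies on exact cancellation. It does not settle approximate counting, uniform sampling, or polynomial-delay enumeration of polygonalizations.
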